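# Corner energies and the universality of stripes in spin models with competing interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Ising spins in dimension $d\ge2$ with a nearest neighbor ferromagnetic coupling $J$ and a general antiferromagnetic potential $v\ge0$. We prove that, if $v$ has a finite second moment and is not supported on the coordinate axes, then for $J$ just below the ferromagnetic threshold $J_c$ every ground state in every periodic box is striped. No reflection positivity, monotonicity or power law behavior is assumed. The same conclusion holds for every potential comparable to $r^{-d-2}$. This exponent is sharp: for each $d<p<d+2$ we give a reflection positive potential, homogeneous of degree $-p$, for which a checkerboard beats all striped states at arbitrarily large scales. We also prove exact periodicity for rapidly decaying potentials, obtain stripes for Kac potentials uniformly in the range, and disprove a conjectured checkerboard phase.

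## 1. Introduction

Short range attraction and longer range repulsion often combine to produce stripes, apparently with little regard for the form of the repulsion. Giuliani, Lebowitz and Lieb [1] proposed an explanation: the corners of domain walls cost energy, and stripes have no corners. Here we turn this explanation into a theorem about the true ground states, and we find the decay rate at which it ceases to be universal.

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $d\ge2$. We identify a configuration $\sigma\in\{\pm1\}^\Lambda$ with its periodic extension, and set
$$H_L(\sigma)=\frac12\sum_{x\in\Lambda}\sum_{n\in\mathbb Z^d\setminus\{0\}}\big[v(n)-J\delta_{|n|,1}\big](\sigma_x\sigma_{x+n}-1).\tag{1.1}$$
Throughout, $J>0$, and $v\ge0$ is summable and invariant under permutations and sign changes of the coordinates. The ferromagnetic threshold [1] is
$$J_c=\tfrac12\sum_n|n_1|v(n)\in[0,\infty].$$
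We call $\sigma$ *striped* if it depends on at most one coordinate.

In [1], for $d=2$, stripes were compared with other arrangements of widely separated straight walls when $v\le K|n|^{-4-\delta}$. They were also shown to beat large checkerboards for exponentials and powers $p>2$ of the Manhattan distance. Later work established exact optimality for particular potentials. For $v=|n|^{-p}$ and $J$ near $J_c$, this was done by Giuliani and Seiringer [4] for $p>2d$, building on [3], and by Daneri and Runa [6] for $p\ge d+2$. For the dipolar potential, Fermi and Giuliani [12] proved optimality among states with straight walls.

In the continuum there are results for reflection positive power-like kernels [5–7], for exponents slightly below $d+2$ [8], for a Yukawa kernel in the Manhattan distance [9], and for isotropic models with power law [10] or Coulomb and Yukawa [11] repulsion. All these works rely on a specific form of the kernel, or on power law bounds together with reflection positivity. To our knowledge, no result has covered a general potential.

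Our result is stated in terms of
$$w(m)=\sum_{n:\,|n_1|=m}v(n),\qquad U(r)=\sum_{m\ge1}w(m)(m-r)_+,\qquad \kappa(r)=2\sum_{n:\,|n_1|,|n_2|\le r}|n_1n_2|\,v(n).$$
Here $2U(r)$ is the repulsion, per unit area, of two parallel walls at distance $r$. The quantity $\kappa(r)$ is the corner energy of [1], cut off at scale $r$.

The striped state $\sigma_x=s(x_1)$ has energy $L^{d-1}H^1_L(s)$, where
$$H_L^1(s)=2JD_s(1)-\sum_{m\ge1}w(m)D_s(m),\qquad D_s(m)=\#\{x\in\mathbb Z/L\mathbb Z:\ s(x)\ne s(x+m)\}.$$
Let $E_L=\min_sH^1_L(s)$ be the ground state energy of this chain.

Let $N(\sigma)$ be the number of *corner sites*, that is, sites with broken bonds in two different coordinate directions. If $N(\sigma)=0$, a broken bond forces all parallel bonds crossing the same hyperplane to be broken, and two such hyperplanes cannot intersect. Hence $N(\sigma)=0$ exactly when $\sigma$ is striped.

**Theorem 1.** *Suppose that $J_c<\infty$, that $v$ is not supported on the coordinate axes, and that*
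$$\limsup_{r\to\infty}\frac{r\,U(r)}{\kappa(r)}<\delta_d:=10^{-5}d^{-2}.\tag{1.2}$$
*Then there are $J_0<J_c$ and $c>0$ such that, for all $J\in(J_0,J_c)$, all $L$ and all $\sigma$,*
$$H_L(\sigma)\ \ge\ L^{d-1}E_L+c\,N(\sigma).\tag{1.3}$$
*Thus the ground states are exactly the states $\sigma_x=s(x_i)$ with $s$ a ground state of the chain. For $v$ not supported on the axes, (1.2) holds in each of the following cases:*

*(a) $\sum_n|n|^2v(n)<\infty$;*

*(b) $c_1|n|^{-p}\le v(n)\le c_2|n|^{-p}$ with $c_1>0$ and $p>d+2-\varepsilon$, where $\varepsilon>0$ depends only on $d$ and $c_2/c_1$.*

Case (a) contains all the potentials in the corner argument of [1], except those supported on the axes. That exception is necessary. For such potentials the product $\prod_is(x_i)$ of optimal chains has energy $dL^{d-1}E_L$, and $E_L<0$ for $J<J_c$ and large $L$.

Equal spacing of the stripes is now a purely one-dimensional question. Let $s_h$ consist of alternating blocks of length $h$, and let $e_s(h)$ be the energy per site of $s_h(x_1)$.

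**Theorem 2.** *Assume the hypotheses of Theorem 1 and one of the following:*

*(i) $w(m)=\int e^{-\alpha m}\nu(d\alpha)$ for $m\ge1$, with $\nu$ a positive measure on $(0,\infty)$;*

*(ii) $w$ has finite support;*

*(iii) $w$ is eventually positive and non-increasing, and $w(\lceil\lambda m\rceil)/w(m)\to0$ for every $\lambda>1$.*

*Let $J<J_c$ be close enough to $J_c$, let $h^*$ minimize $e_s$, and let $2h^*$ divide $L$. Then the ground states are the translates of the states $s_h(x_i)$, where $h$ minimizes $e_s$ and $2h$ divides $L$.*

Case (i) is the reflection positive one, for which the chain was solved in [2]. Case (iii) includes $v=e^{-|n|^\beta}$ for every $\beta>0$. Letting $L\to\infty$ in (1.3) shows that, in all three cases, any finite modification $\sigma$ of $s_{h^*}(x_1)$ raises the infinite volume energy by at least $cN(\sigma)$.

The paper [1] ends by asking why potentials decaying more slowly than $r^{-4}$ in $d=2$ always seem to favor stripes. In general they do not.

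**Theorem 3.** *Let $d<p<d+2$ and*
$$v(n)=\sum_{i=1}^d\Big(|n_i|+A\sum_{j\ne i}|n_j|\Big)^{-p}.\tag{1.4}$$
*If $A$ is large enough, there is $J_0<J_c$ such that, for every $J\in(J_0,J_c)$, some checkerboard has strictly lower energy per site than all striped states. In particular, in large boxes no ground state is striped. (Here $J_c=\infty$ if $p\le d+1$.)*

The potential (1.4) is reflection positive and comparable to $|n|^{-p}$. Theorems 1 and 3 therefore show that stripes form near $J_c$ for *all* potentials comparable to $|n|^{-p}$ if and only if $p\ge d+2$.

Section 2 splits the energy into line and corner terms. Section 3 proves Theorem 1 through an explicit criterion at fixed $J$, and Section 4 proves Theorem 3. Appendix A treats the periodicity of the chain. Appendix B concerns Kac potentials and the checkerboard phase conjectured in [1].

## 2. Lines and corners

In this section and the next, $J<J_c<\infty$. We write $t=2(J_c-J)>0$, so that $-t$ is the surface tension of a flat wall.

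Let $D(n)=\#\{x\in\Lambda:\sigma_x\ne\sigma_{x+n}\}$. Then $H_L=2J\sum_iD(e_i)-\sum_nv(n)D(n)$, and therefore
$$H_L(\sigma)=\sum_{\text{lines }\mathcal L}H_L^1(\sigma|_{\mathcal L})+I(\sigma),\qquad I(\sigma)=\sum_nv(n)\Big[\sum_iD(n_ie_i)-D(n)\Big].\tag{2.1}$$
The first sum runs over the $dL^{d-1}$ lattice lines parallel to the axes. This slicing, and the idea of bounding the two parts through gaps and rectangles, come from Goldman and Runa [5] and from [6].

**The corner term.** Fix $i\ne j$ and $q,q'\ge1$. We call the rectangle with vertices $x,\ x+qe_i,\ x+q'e_j,\ x+qe_i+q'e_j$ *bent* if its mixed difference is nonzero:
$$\sigma_x-\sigma_{x+qe_i}-\sigma_{x+q'e_j}+\sigma_{x+qe_i+q'e_j}\ne0 .$$
Let $Q_{ij}(q,q')$ be the number of $x\in\Lambda$ for which this happens, and put $Q_{ij}=0$ if $qq'=0$.

The number of sides joining opposite spins, minus the number of such diagonals, is $1$ or $4$ for a bent rectangle and $0$ otherwise. Summing over $x$ gives
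$$2D(qe_i)+2D(q'e_j)-D(qe_i+q'e_j)-D(qe_i-q'e_j)\ge Q_{ij}(q,q').$$
By the triangle inequality for $D$, the bracket in (2.1) is at least $D(n_ie_i)+D(n_je_j)-D(n_ie_i+n_je_j)\ge0$. Averaging over the sign of $n_j$, we obtain, for each pair $i\neq j$,
$$I(\sigma)\ge\frac12\sum_nv(n)\,Q_{ij}(|n_i|,|n_j|).\tag{2.2}$$

**The line term.** We describe a chain by its set of walls $X\subset\mathbb Z+\frac12$. A *gap* is an interval between consecutive walls, and $g$ denotes its length. For any finite or periodic $X$, let $X(x,m)$ be the number of walls in the window $(x,x+m)$, and define
$$\Phi(X)=\sum_{m\ge1}w(m)\sum_x2\Big\lfloor\frac{X(x,m)}2\Big\rfloor,\qquad F(X)=-t|X|+\Phi(X).\tag{2.3}$$
For finite $X$ the sum is over $x\in\mathbb Z$. For periodic $X$, all sums and cardinalities refer to one period.

We have $\sum_xX(x,m)=m|X|$ and $\sum_mmw(m)=2J_c$. Moreover, $s(x)\ne s(x+m)$ exactly when $X(x,m)$ is odd. Hence $H^1_L(s)=F(X)$ when $X$ is the wall set of $s$.

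We need three properties of $\Phi$.

**(P1)** *$\Phi$ is non-negative, and superadditive under arbitrary disjoint unions.* Both statements hold for the function $k\mapsto2\lfloor k/2\rfloor$.

**(P2)** *$\Phi(X)\ge\sum_{\rm gaps}U(g)$.* Indeed, a window with $k$ walls contains $(k-1)_+\le2\lfloor k/2\rfloor$ gaps, and a gap of length $g$ lies in $(m-g)_+$ windows of length $m$.

**(P3)** *If a finite set $C\ne\emptyset$ is repeated periodically, with a gap $g$ between successive copies, the resulting set $X$ has $\Phi(X)\le\Phi(C)+2U(g)$.* Indeed, a window meeting $k\ge1$ copies contains $k-1$ connecting gaps, and its superadditivity excess is at most $2\lfloor k/2\rfloor\le2(k-1)$.

## 3. Comparison of stripes with arbitrary configurations

Each line has energy at least $E_L$, but this bound is too low by a factor $d$. To remove that factor, we assign to each line a set of sites that accounts for its negative energy. We then show that the corner term pays for every site claimed by two lines.

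Define three integer scales $a\le b\le R$ by
$$a=\min\{r\ge0:U(r)<7t\},\quad b=\min\{r\ge0:U(r)\le t\},\quad R=\min\{r\ge0:U(r)\le t/4\}.$$
Since $U(0)=2J_c>t$, we have $b\ge1$.

**Proposition 1.** *Suppose that*
$$\kappa(a)\ge800\,d(d-1)\,tR.\tag{3.1}$$
*Then (1.3) holds for all $L$ and $\sigma$, with $c=v(n^0)/(8d(d-1))$, for any $n^0$ such that $1\le|n^0_1|,|n^0_2|\le a$.*

Note that (3.1) forces $a\ge1$, and also $v(n^0)>0$ for some such $n^0$.

### A. Groups of walls

Let $-\eta$ be the infimum of $F(X)/P$ over all $P\ge1$ and all $P$-periodic sets $X$. The number of walls per period may be odd. Let $\eta_L=-E_L/L$, so that $0\le\eta_L\le\eta$.

**Lemma 1.** *For every finite $C\neq\emptyset$ and every $L$,*
$$\frac t{2R}\le\eta\le\frac tb,\qquad F(C)\ge-\eta\operatorname{diam}C-3t,\qquad(\eta-\eta_L)L\le4t.\tag{3.2}$$

*Proof.* By (P3), walls equally spaced at distance $R$ have energy at most $-t+2U(R)\le-t/2$ per wall. This gives the lower bound on $\eta$. By (P2), a periodic set has $F(X)\ge\sum_{\rm gaps}(U(g)-t)$. Only gaps with $g\ge b$ contribute negatively, and there are at most $P/b$ of them. This gives the upper bound.

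Next, repeat $C$ with connecting gap $b$. By (P3),
$$-\eta(\operatorname{diam}C+b)\le F(C)+2t.$$
Since $\eta b\le t$, the second claim follows.

The last claim is immediate if $L\le b$. Otherwise, take any $P$-periodic $X$ and cut $\mathbb Z$ into intervals of length $L-b$. By (P1), applied over the period $P(L-b)$, one of the pieces $C$ satisfies $F(C)\le(L-b)F(X)/P$.

If $|C|$ is odd, delete one wall, at a cost of at most $t$. Now repeat $C$ with period $L$, at a cost of at most $2U(b)\le2t$. The result is the wall set of an $L$-periodic chain. Optimizing over $X$ gives $E_L\le-\eta(L-b)+3t\le-\eta L+4t$. ∎

### B. The energy of one line

Let $s$ be an $L$-periodic chain with wall set $X$. We call a gap *short* if $g<a$, and put
$$S(s)=\sum_{\text{short gaps}}U(g).$$
Let $Y$ be the set of endpoints of short gaps. The remaining walls, $X'=X\setminus Y$, are called *isolated*. The chain is constant on the $a$ sites on either side of an isolated wall.

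Put $\ell=\lceil4t/\eta\rceil$, and let $V(s)\subset\mathbb Z/L\mathbb Z$ be the set of sites at distance less than $\ell$ from $X'$.

**Lemma 2.** $\ H^1_L(s)\ge-\eta_L|V(s)|+\frac17S(s)$.

*Proof.* Write $V=V(s)$ and $S=S(s)$, and let $M$ be the number of short gaps. Each short gap has $U(g)\ge7t$, so $Mt\le S/7$. Since $|Y|\le2M$, properties (P1) and (P2) give
$$F(X)\ge F(X')+S-2Mt\ge F(X')+\tfrac57S.\tag{3.3}$$

If $V$ is empty or is the whole line, then $F(X')\ge-\eta|V|$.

Otherwise, cut $X'$ at all its gaps longer than $2\ell$. This produces finite clusters $C$, at least one per period. Their $\ell$-neighborhoods are disjoint and contain $\operatorname{diam}C+2\ell$ sites each. By (P1) and Lemma 1,
$$F(X')\ge-\eta|V|+\sum_C(2\eta\ell-3t)\ge-\eta|V|+5t.\tag{3.4}$$

By Lemma 1 again, replacing $\eta$ by $\eta_L$ in the term $-\eta|V|$ costs at most $4t$. There are three cases.

- If $M\ge1$, then $4t\le\frac47S$, and (3.3) gives the claim.
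- If $M=0$ and $V$ is neither empty nor the whole line, (3.4) gives the claim.
- In the remaining case, either $s$ is constant or the claim reads $H^1_L(s)\ge E_L$. ∎

### C. Sites claimed twice

Let $V_i\subset\Lambda$ be the union of the sets $V(\sigma|_{\mathcal L})$ over all lines parallel to $e_i$.

**Lemma 3.** *For $i\ne j$ and $1\le q,q'\le a$,*
$$Q_{ij}(q,q')\ge qq'\Big(\frac\eta{10t}\Big)^2|V_i\cap V_j|.$$

*Proof.* Put $K=\lceil\ell/q\rceil$ and $K'=\lceil\ell/q'\rceil$, and let $x\in V_i\cap V_j$. Walk from $x$ in steps of length $q$ towards an isolated wall on the line through $x$ in direction $e_i$. The wall is crossed within $K$ steps, and the crossing step changes the spin because $q\le a$. Hence $\sigma_{x+kqe_i}=-\sigma_x$ for some $|k|\le K$. Likewise, $\sigma_{x+k'q'e_j}=-\sigma_x$ for some $|k'|\le K'$.

The large rectangle spanned by these three points has mixed difference $3\sigma_x\pm1\ne0$. Up to sign, this is the sum of the mixed differences of the $q\times q'$ rectangles that tile it. So one of the $4KK'$ small rectangles of the grid centered at $x$ is bent. Summing over $x$,
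$$|V_i\cap V_j|\le4KK'\,Q_{ij}(q,q').$$
Finally, $Kq\le\ell-1+q\le4t/\eta+b\le5t/\eta$, and the same bound holds for $K'q'$. ∎

### D. Proof of Proposition 1

Insert Lemma 3 into (2.2), and use $\eta\ge t/2R$ and (3.1). For each $i\ne j$,
$$I\ge\frac{\kappa(a)\,\eta^2}{400\,t^2}|V_i\cap V_j|\ge\frac{\kappa(a)}{800\,tR}\,\eta\,|V_i\cap V_j|\ge d(d-1)\,\eta\,|V_i\cap V_j|.$$
Therefore $\eta\sum_{i<j}|V_i\cap V_j|\le I/2$. We also have
$$\sum_i|V_i|\le L^d+\sum_{i<j}|V_i\cap V_j|.$$
Let $\bar S$ be the sum of $S(\sigma|_{\mathcal L})$ over all lines. Then (2.1) and Lemma 2 yield
$$H_L(\sigma)\ge-\eta_L\sum_i|V_i|+\tfrac17\bar S+I\ \ge\ L^{d-1}E_L+\tfrac17\bar S+\tfrac12I.\tag{3.5}$$

It remains to count the corner sites. We may assume $v_*:=v(n^0)>0$. Let $q=|n_1^0|$, $q'=|n_2^0|$ and $r=\max(q,q')\le a$. A gap with $g<r$ is short and has $U(g)\ge v_*$, so there are at most $\bar S/v_*$ such gaps. By (2.2), $Q_{ij}(q,q')\le2I/v_*$.

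Let $x$ have broken bonds in directions $i<j$, and consider the two gaps that begin just beyond these bonds. If one of them is shorter than $r$, then $x$ is one of the two sites bordering that gap. Otherwise $\sigma_{x\pm qe_i}=\sigma_{x\pm q'e_j}=-\sigma_x$ for suitable signs, and $x$ is a vertex of a bent $q\times q'$ rectangle. Consequently
$$N(\sigma)\le\frac{2\bar S}{v_*}+4\sum_{i<j}Q_{ij}(q,q')\le\frac{2\bar S+4d(d-1)I}{v_*}.$$
Together with (3.5), this proves the proposition. ∎

### E. Proof of Theorem 1

Fix $n^0$ with $n_1^0n_2^0\ne0$ and $v(n^0)>0$, and let $r=\max(|n^0_1|,|n^0_2|)$. Since $U(r-1)>0$, we have $a\ge r$ for small $t$. It therefore suffices to verify (3.1) for small $t$.

If $v$ has finite range, then $R$ stays bounded while $\kappa(a)\ge2v(n^0)$, and we are done.

Otherwise $a\to\infty$ as $t\to0$. Write $\delta=\delta_d$ and $a'=\lfloor a/2\rfloor$. For small $t$ we have $a\ge2$ and $\rho\,U(\rho)\le\delta\kappa(\rho)$ for all $\rho\ge a'$. Since $t<4U(R-1)$,
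$$tR\le8(R-1)U(R-1)\le8\delta\kappa(R).\tag{3.6}$$

To pass from $\kappa(R)$ to $\kappa(a)$, observe that
$$m^2\le12a'(m-a')\quad(a<m\le2a),\qquad m^2\le2R(m-a)\quad(2a<m\le R).$$
Hence
$$\kappa(R)-\kappa(a)\le4\sum_{a<m\le R}m^2w(m)\le48a'U(a')+8RU(a)\le48\delta\kappa(a)+56tR.$$
Inserting this into (3.6) gives
$$(1-448\delta)\,tR\le8\delta(1+48\delta)\,\kappa(a).$$
Thus $tR\le16\delta\kappa(a)$, which implies (3.1).

Finally we check (1.2) in the two cases listed. In case (a), $rU(r)\le\sum_{m>r}m^2w(m)\to0$, while $\kappa(r)$ is non-decreasing and eventually positive.

In case (b) we may assume $d+\frac32\le p\le d+2$, since $p>d+2$ falls under (a). For large $r$, with $C$ depending only on $d$,
$$rU(r)\le Cc_2\,r^{d+2-p},\qquad\kappa(r)\ge C^{-1}c_1\int_1^r\rho^{\,d+1-p}\,d\rho.$$
The upper limit in (1.2) is thus at most $C^2(c_2/c_1)(d+2-p)$. ∎

## 4. The case $p<d+2$

We now prove Theorem 3. Let $\theta(y)=\operatorname{dist}(y,2\mathbb Z)$. The fraction of sites with $s_h(x)\ne s_h(x+m)$ is $\theta(m/h)$, so
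$$e_s(h)=\frac{2J}h-\sum_nv(n)\,\theta(n_1/h).\tag{4.1}$$

As in [1], we compare these stripes with the checkerboard $s_{2h}(x_1)s_{2h}(x_2)$, which has the same density of broken bonds. Denote its energy per site by $e_c(2h)$. Then
$$e_s(h)-e_c(2h)=\sum_nv(n)f(n/h),$$
where
$$f(y)=\varphi(y_1)-2\theta(y_1/2)\,\theta(y_2/2),\qquad\varphi(y_1)=\operatorname{dist}(y_1,4\mathbb Z)-\operatorname{dist}(y_1,2\mathbb Z).$$
The function $\varphi$ is non-negative, vanishes on $[-1,1]$, and is not identically zero. In particular $|f(y)|\le C\min(1,|y|^2)$.

Extend (1.4) to $\mathbb R^d\setminus\{0\}$. By homogeneity and dominated convergence, for $d<p<d+2$,
$$\lim_{h\to\infty}h^{p-d}\big[e_s(h)-e_c(2h)\big]=\int_{\mathbb R^d}v(y)f(y)\,dy.\tag{4.2}$$

In the $i$-th term of (1.4), substitute $y_i=z_i$ and $y_j=z_j/A$ for $j\ne i$. That term contributes $A^{1-d}\int\|z\|_1^{-p}f(y)\,dz$. At least one of $y_1,y_2$ tends to zero as $A\to\infty$. So the product $\theta(y_1/2)\theta(y_2/2)$ tends to zero, and it is dominated by $\min(1,|z|^2)$. Keeping $\varphi$ only in the term $i=1$, we find
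$$\liminf_{A\to\infty}A^{d-1}\int vf\,dy\ \ge\ \int\|z\|_1^{-p}\varphi(z_1)\,dz>0.$$
Fix $A$ for which (4.2) is positive. Then $e_c(2h)<e_s(h)$ for all $h\ge h_0$, where $h_0$ does not depend on $J$.

By (4.1),
$$h\,e_s(h)=2J-\sum_mw(m)\operatorname{dist}(m,2h\mathbb Z).$$
The sum is finite, is strictly less than $2J_c$, and tends to $2J_c$ as $h\to\infty$. Also $e_s(h)\to0$ as $h\to\infty$. Hence, for $J<J_c$, the function $e_s$ has a negative minimum at some $h^*$. For $J$ close enough to $J_c$, we have $e_s(h)>0$ for all $h<h_0$, so $h^*\ge h_0$.

Writing $\rho^{-p}=\Gamma(p)^{-1}\int_0^\infty\alpha^{p-1}e^{-\alpha\rho}d\alpha$ in (1.4) shows that $w$ has the form (i) of Theorem 2. By Lemma 4 in Appendix A, every striped state in every box has energy per site at least $e_s(h^*)>e_c(2h^*)$. On the other hand, the checkerboard restricted to $\Lambda$ has energy $e_c(2h^*)L^d+o(L^d)$, because $v$ is summable. ∎

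To summarize, a positive corner energy forces striped ground states near $J_c$ for every potential with a finite second moment, and more generally whenever (1.2) holds. Below the exponent $d+2$ the outcome depends on the angular shape of the potential, so no argument based only on the decay rate and reflection positivity can succeed there. We have not treated the Euclidean and Manhattan power laws with $p$ well below $d+2$. Nor do we claim equal stripe widths outside the classes of Theorem 2.

## Appendix A. Periodicity of the stripes

By Theorem 1, it suffices to prove the assertion of Theorem 2 for the chain. Let $g_i$ be the successive gaps of a non-constant chain $s$, and put $G_{i,k}=g_i+\dots+g_{i+k-1}$.

A window with $j$ walls contains $(j-k)_+$ blocks of $k$ consecutive gaps, and $\lfloor j/2\rfloor=\sum_{k\ge1}(-1)^{k+1}(j-k)_+$. Whenever $\sum_kU(k)<\infty$, (2.3) therefore gives
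$$H^1_L(s)=\sum_i\Big[-t+2\sum_{k\ge1}(-1)^{k+1}U(G_{i,k})\Big],\qquad g\,e_s(g)=-t+2\sum_{k\ge1}(-1)^{k+1}U(kg).\tag{A.1}$$

### 1. Reflection positive interactions

Case (i) follows from the chessboard estimate of [2], of which we give a direct proof.

**Lemma 4.** *If $w\not\equiv0$ is summable and of the form (i), then $H^1_L(s)\ge\sum_ig_ie_s(g_i)$. Equality holds only if all gaps are equal.*

*Proof.* The difference of the two sides is independent of $J$ and linear in $w$. So we may take $w(m)=e^{-\alpha m}$, in which case $U(r)=U(0)e^{-\alpha r}$.

Put $\xi_i=e^{-\alpha g_i}$ and $z_i=\sum_{k\ge1}(-1)^{k+1}e^{-\alpha G_{i,k}}$. By (A.1), the difference equals
$$2U(0)\sum_i\Big[z_i-\frac{\xi_i}{1+\xi_i}\Big].$$
The recursion $z_i=\xi_i(1-z_{i+1})$ gives the identity
$$z_i-\frac{\xi_i}{1+\xi_i}=\frac{z_i^2-z_{i+1}^2}2+\frac{1-\xi_i^2}2\Big(z_{i+1}-\frac{\xi_i}{1+\xi_i}\Big)^2.$$
The first term on the right sums to zero over a period, and the second is non-negative. Equality forces $z_i=z_{i+1}=\xi_i/(1+\xi_i)$ for all $i$, so all the gaps agree. ∎

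### 2. Finite range

Let $s$ be a ground state of the chain, with $2h^*$ dividing $L$. In both remaining cases, all its gaps satisfy $g\ge b$. Otherwise, by (P1), deleting the two endpoints of a gap with $g<b$ would lower the energy by at least $2U(g)-2t>0$.

In case (ii) with $t$ small, $b$ is the largest point of the support of $w$. By (P2), $e_s(g)>0$ for $g<b$, while $e_s(g)=-t/g$ for $g\ge b$. So $h^*=b$. For the ground state, $\Phi(X)=0$ and $H^1_L(s)=-t|X|\ge-tL/b$. Equality holds exactly when all gaps equal $b$.

### 3. Rapid decay

In case (iii), $b\to\infty$ as $t\to0$. All the $o(\cdot)$ terms below refer to this limit and are independent of $L$.

For large $m$ we have $w(2m)\le2^{-10}w(m)$. Hence $w(m')\le C(m/m')^{10}w(m)$ for $m'\ge m$, and $U(r)\le Cr^2w(r)$ for large $r$. By monotonicity, $U(r)\ge\frac12(\mu-1)^2r^2w(\lceil\mu r\rceil)$ for every $\mu>1$ and large $r$. Put $w_0=w(\lfloor5b/2\rfloor)$. Using (iii) and $U(b)\le t$, we obtain
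$$\sum_{k\ge3}k^4w(kb)=o(w_0),\qquad\sum_{k\ge3}kU(kb)=o(t),\qquad U(\lceil9b/8\rceil)=o(t).\tag{A.2}$$

By (A.1),
$$H^1_L(s)=\sum_ig_ie_s(g_i)+2\sum_{k\ge2}(-1)^k\sum_iT_{i,k},\qquad T_{i,k}=\frac1k\sum_{j=i}^{i+k-1}U(kg_j)-U(G_{i,k}).$$
The second difference of $U$ is $w$. So $U$ is convex and $T_{i,k}\ge0$.

Call a gap *wide* if $g>5b/4$, and let $B$ be the number of wide gaps. Let $Z$ be the sum of $(g_i-g_{i+1})^2$ over adjacent pairs in which neither gap is wide. For a block with no wide gap, the bounds on the second difference of $U$ give
$$T_{i,2}\ge\tfrac12w_0(g_i-g_{i+1})^2,\qquad T_{i,k}\le\tfrac12w(kb)\,k^3\sum_{j=i}^{i+k-2}(g_j-g_{j+1})^2.$$
At most $kB$ blocks of length $k$ contain a wide gap, and each of them has $T_{i,k}\le U(kb)$. Thus, by (A.2),
$$H^1_L(s)-Le_s(h^*)\ge\sum_ig_i\big[e_s(g_i)-e_s(h^*)\big]+(1-o(1))\,w_0Z-o(t)\,B.\tag{A.3}$$

Testing with the width $\lceil9b/8\rceil$, and using (P3) and (A.2), we get $e_s(h^*)\le-(\frac89-o(1))\,t/b$. Since $g\,e_s(g)\ge-t$, each wide gap contributes at least $(\frac19-o(1))\,t$ to the sum in (A.3). The other gaps contribute non-negative amounts.

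The left side of (A.3) is at most zero for a ground state. So, for small $t$, we must have $B=Z=0$, and the common length of the gaps minimizes $e_s$. This completes the proof of Theorem 2. ∎

## Appendix B. Kac interactions

For $v(n)=\gamma^2e^{-\gamma\|n\|_1}$ in $d=2$, Appendix C of [1] predicts two regimes: stripes when $J$ is near $J_c\sim2/\gamma$, and a periodic checkerboard ground state when $J$ is fixed and $\gamma$ is small. We prove the first prediction for general Kac potentials, and show that the second fails.

**Proposition 2.** *Let $v(n)=\gamma^dv_0(\gamma n)$, where $v_0\not\equiv0$ is continuous, non-negative and lattice symmetric, and $v_0(y)\le C(1+|y|)^{-d-2-\epsilon}$ for some $\epsilon>0$. There are $\gamma_0,c_0>0$ such that all ground states, in all boxes, are striped whenever $\gamma<\gamma_0$ and $(1-c_0)J_c<J<J_c$.*

*Proof.* Choose $y$ with $v_0(y)>0$ and $y_1>y_2>0$, and let $r=\lfloor y_1/\gamma\rfloor$. For small $\gamma$, Riemann sums over a neighborhood of $y$ give $U(r)\ge c'\gamma^{-1}$ and $\kappa(r)\ge c'\gamma^{-2}$. Hence, for small $\gamma t$, we have $a>r$ and $\kappa(a)\ge c'\gamma^{-2}$.

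The decay of $v_0$ gives $U(\rho)\le C\gamma^{-1}(\gamma\rho)^{-1-\epsilon}$. Therefore
$$tR\le C\gamma^{-2}(\gamma t)^{\epsilon/(1+\epsilon)}.$$
So (3.1) holds once $\gamma t$ is below a constant independent of $\gamma$. Since $J_c\le C/\gamma$, Proposition 1 gives the result. ∎

**Proposition 3.** *Let $d=2$, and suppose that $v(n_1,n_2)$ is non-increasing in $|n_1|$ for each $n_2\neq0$. If $J>\sum_{m\ge1}m\,v(0,m)$, then no checkerboard $s_{h_1}(x_1)s_{h_2}(x_2)$ minimizes the energy per site.*

*Proof.* We slide every second row of tiles by one site. Put $u=s_{h_2}$ and $f_\pm(x)=\frac12[s_{h_1}(x-1)\pm s_{h_1}(x)]$. The new configuration is
$$\sigma'_x=f_+(x_1)u(x_2)+f_-(x_1).$$

Denote by $C_f$ the spatially averaged autocorrelation of a periodic function $f$. Then $C_{s_{h_1}}=C_{f_+}+C_{f_-}$. Since $u$ has mean zero, the correlation at displacement $n$ changes by
$$C_{f_-}(n_1)\big[1-C_u(n_2)\big]=2C_{f_-}(n_1)\,\theta(n_2/h_2).$$
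Moreover, $C_{f_-}(kh_1)=(-1)^k/h_1$, and $C_{f_-}$ vanishes elsewhere. The energy per site therefore changes by
$$-\frac{2J}{h_1h_2}+\frac1{h_1}\sum_{n_2\ne0}\theta(n_2/h_2)\sum_{k\in\mathbb Z}(-1)^kv(kh_1,n_2).$$
By monotonicity, the alternating sum is at most $v(0,n_2)$. Also $\theta(n_2/h_2)\le|n_2|/h_2$. So the change is at most
$$\frac2{h_1h_2}\Big[\sum_{m\ge1}m\,v(0,m)-J\Big]<0.\qquad∎$$

For the exponential Kac potential,
$$\sum_{m\ge1}m\,v(0,m)=\frac{(\gamma/2)^2}{\sinh^2(\gamma/2)}<1.$$
The conjectured checkerboard phase is therefore absent for every $J\ge1$ and every $\gamma>0$. Proposition 3 also applies to (1.4) in $d=2$ with $J$ near $J_c$. In that example the ground states in large boxes are neither stripes nor checkerboards.
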